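\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathcal G}
\newcommand{\Ha}{\mathcal H}
\newcommand{\X}{\mathcal X}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Minimality and regularity of crack-tips]{Global minimality and regularity of the crack-tip singularity of the Griffith functional}
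\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the opening crack-tip is a global minimizer of the Griffith energy of isotropic plane elasticity. The same holds for the straight crack front in three dimensions when the Poisson ratio lies in $[0,1/3]$. We deduce that a minimizing planar crack which is close to a half-line is, in a smaller ball, a single arc of class $C^2$ up to its tip. No connectedness is assumed.
\end{abstract}

\maketitle

\section{Introduction}

Free discontinuity problems balance a bulk energy against the measure of an unknown set across which the state may jump. Their scalar model is the Mumford-Shah functional \cite{MS}. Brittle fracture \cite{Gri,FM} is described by its elastic counterpart, the \emph{Griffith functional}
\begin{equation}\label{eq:G}
\G(u,K;\Omega):=\int_{\Omega\setminus K}\A e(u):e(u)\dd x+\Ha^{N-1}(K\cap\Omega)\,.
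\end{equation}
Here $\Omega\subset\R^N$ is open, the crack $K$ is closed, $e(u)$ is the symmetric gradient of the displacement $u$, and $\A$ is an isotropic elasticity tensor.

Minimizers with closed crack exist by \cite{CFI,CC}. In the plane one expects, following Mumford and Shah, that $K$ consists of regular arcs with only two kinds of singular points:
\begin{itemize}
\item \emph{crack-tips}, where an arc ends,
\item \emph{triple points}, where three arcs meet at equal angles.
\end{itemize}
For the scalar functional this has recently been proved \cite{Dea,OAI}. For \eqref{eq:G} it is open.

Neither functional is convex, so a critical configuration need not be minimal, and the question is hardest at the singular points. In the scalar case, triple points were treated by calibrations in \cite{ABD,Mora}. Cristoferi \cite{Cri} extended to them the second variation criterion developed for regular cracks in \cite{CMM,BM}. The minimality of the scalar crack-tip, conjectured by De Giorgi, is the subject of the monograph of Bonnet and David \cite{BD}. A short proof based on the regularity theory appeared in \cite{DDF}, and Carioni and Patrini \cite{CP} showed that no calibration in the sense of \cite{ABD} exists. Regularity up to the scalar tip was obtained in \cite{AM,DFG}.

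Much less is known for \eqref{eq:G}, where neither a maximum principle nor a coarea formula is available. Planar cracks are regular outside a set of dimension less than one \cite{BIL,FLS,FLS2}, and blow-up limits are global minimizers \cite{LL}. The closest work to ours is that of Labourie, Lemenant and Nahon \cite{LLN}, an elastic analogue of Bonnet's theorem \cite{Bon}. They prove that a global minimizer with non-empty \emph{connected} crack can only be a line, a triple point or the crack-tip in the opening mode (mode I). They also describe connected minimizing cracks near a tip up to a homeomorphism. They leave open whether the crack-tip, the basic singular solution of fracture mechanics, is a minimizer at all.

We answer this question and prove the regularity of minimizers near a tip without topological assumptions. The main results are as follows.
\begin{itemize}
\item In the plane, the opening crack-tip has strictly less energy than any other pair that agrees with it outside a ball (Theorem~\ref{thm:min2}).
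\item In $\R^3$, the half-plane crack with the corresponding plane strain displacement is a global minimizer if the Poisson ratio lies in $[0,1/3]$ (Theorem~\ref{thm:min3}).
\item If the crack of a planar minimizer is close, in the Hausdorff distance, to a radius of a ball, then in a smaller ball it is a single arc. The arc is of class $C^{2,s}$ up to its tip for all $s<1/2$, and its curvature vanishes there (Theorem~\ref{thm:reg}).
\item A planar global minimizer whose crack has a half-line among its blow-down limits is a crack-tip (Theorem~\ref{thm:rig}).
\end{itemize}
The second-to-last statement rules out both spiralling cracks and small cracks accumulating at a tip.

The proof of minimality rests on the observation that both terms of \eqref{eq:G} can be estimated from below by integrals over the space of lines. For the length this is a weighted Crofton formula. For the elastic energy it is the Fourier slice theorem for the X-ray transform of the strain. Each direction then carries a scalar problem on the real line, namely the thin one-phase problem of \cite{CRS}, and the crack-tip solves all these problems at once.

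The tools are collected in Section~\ref{sec:prel}. In Section~\ref{sec:var} we write the variations of the energy around a tip, and in Section~\ref{sec:min} we prove minimality, with an explicit remainder. In Section~\ref{sec:reg} this remainder is used to control the part of the crack about which nothing is known a priori. Section~\ref{sec:app} gives sharp bounds on the energy released by cracks of arbitrary shape.

We do not prove the full analogue of the Mumford-Shah conjecture for \eqref{eq:G}: global minimizers with disconnected crack that are far from a half-line at all large scales are not excluded here. The three-dimensional problem for the remaining Poisson ratios is also left open.

\section{Setting}

Throughout, $N=2$ except in Theorem~\ref{thm:min3} and its proof, and we identify $\R^2$ with $\C$. For a matrix $A$ we write $A[\xi,\xi]:=A\xi\cdot\xi$. We set
\[
\A e:=\lambda(\tr e)\mathrm{Id}+2\mu e\,,\qquad W(e):=\A e:e\,,\qquad p:=\frac{\lambda}{2(\lambda+\mu)}\,,
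\]
where $\mu>0$ and $N\lambda+2\mu>0$. The number $p$ is the Poisson ratio, and $\sigma:=\A e(u)$ is the stress. Multiplying all displacements by a constant, we may and do assume that
\[
4\mu(\lambda+\mu)=\lambda+2\mu\,,\qquad\text{that is,}\qquad 2\mu=1-p\,.
\]
Minimizing $W$ over the remaining entries of $e$, one finds for $N=2$
\begin{equation}\label{eq:W2}
W(e)\ge e[\xi,\xi]^2\qquad\text{for }|\xi|=1\,,
\end{equation}
with equality for a suitable choice of those entries. For $N=3$ one finds
\begin{equation}\label{eq:W3}
W(e)\ge(1-p)|A|^2+p(\tr A)^2\,,
\end{equation}
where $A$ is the restriction of the quadratic form $e$ to any plane.

\begin{definition}
A pair $(u,K)$ is \emph{admissible} in $\Omega$ if $K$ is relatively closed, has positive $\Ha^{N-1}$ measure in every ball centered on it, $u\in H^1_{\rm loc}(\Omega\setminus K;\R^N)$, and the energy is locally finite. A \emph{competitor} in a ball $B\Subset\Omega$ is an admissible pair $(v,L)$ that agrees with $(u,K)$ outside $B$. It is \emph{topological} if any two points of $\Omega\setminus(K\cup B)$ separated by $K$ are also separated by $L$.

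We call $(u,K)$ an \emph{absolute minimizer} if $\G(u,K;B)\le\G(v,L;B)$ for all balls and all competitors, and a \emph{minimizer} if this holds for the topological ones. A minimizer in $\R^N$ is \emph{global}.
\end{definition}

Both notions are invariant under the scaling $(u,K)\mapsto(r^{-1/2}u(r\,\cdot),K/r)$ and under the addition of rigid motions, that is, affine maps with skew gradient. We prove minimality in the stronger sense and regularity in the weaker one.

\begin{definition}
Let $K_0:=(-\infty,0]\times\{0\}$ and, for $x=re^{i\phi}$ with $|\phi|<\pi$,
\[
u_0(x):=\frac{3-4p-\cos\phi}{2(1-p)}\sqrt{\frac r\pi}\,\Bigl(\cos\frac\phi2,\ \sin\frac\phi2\Bigr)\,.
\]
A \emph{crack-tip} is a pair obtained from $(\pm u_0,K_0)$ by a rotation, a translation and the addition of a rigid motion.
\end{definition}

This is the classical opening mode solution. Its jump from below to above $K_0$ is
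\begin{equation}\label{eq:jump}
u_0^+-u_0^-=4\sqrt{|x_1|/\pi}\;e_2\,.
\end{equation}
Its stress is $\sigma_0=\cof D^2\psi_0$, where
\[
\psi_j:=r^{3/2}f_j(\phi)\,,\qquad f_0:=\frac2{3\sqrt\pi}\cos^3\frac\phi2\,,\qquad f_1:=\frac1{\sqrt\pi}\sin\phi\,\cos\frac\phi2\,.
\]
The function $\psi_1$ is the Airy function of the sliding mode. We have
\begin{equation}\label{eq:trace}
\tr\sigma_0=\Delta\psi_0=\frac{\cos(\phi/2)}{\sqrt{\pi r}}\,,\qquad\Delta\psi_1=\frac{\sin(\phi/2)}{\sqrt{\pi r}}\,.
\end{equation}

\begin{definition}
For $B_r(x)\subset\Omega$ we set
\[
\beta(x,r):=\frac1r\min_H\max\Bigl\{\sup_{K\cap B_r(x)}\dist(\cdot,H)\,,\ \sup_{H\cap B_r(x)}\dist(\cdot,K)\Bigr\}\,,
\]
where $H$ runs over the half-lines with endpoint $x$.
\end{definition}

Translating the half-line shows that
\begin{equation}\label{eq:shift}
\rho\,\beta(y,\rho)\le r\,\beta(x,r)+|x-y|\qquad\text{if }B_\rho(y)\subset B_r(x)\,.
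\end{equation}

\section{Preliminary results}\label{sec:prel}

\subsection{Decomposition along lines}
For $\theta\in I:=(-\frac\pi2,\frac\pi2)$ let
\[
n_\theta:=(\cos\theta,\sin\theta)\,,\qquad\xi_\theta:=(-\sin\theta,\cos\theta)\,,\qquad l_{\theta,s}:=\{x\cdot n_\theta=s\}\,.
\]
We write $s_-:=\max\{-s,0\}$, and $s_+^{-1/2}$ stands for $s^{-1/2}$ if $s>0$ and for $0$ otherwise.

\begin{lemma}\label{lem:waves}
For a.e.\ $x\in\R^2$,
\[
\sigma_0(x)=\pi^{-3/2}\int_I\sqrt{\cos\theta}\;(x\cdot n_\theta)_+^{-1/2}\;\xi_\theta\otimes\xi_\theta\dd\theta\,.
\]
\end{lemma}

\begin{proof}
Call $\Sigma$ the right-hand side. Both $\Sigma$ and $\sigma_0$ are symmetric, locally integrable, homogeneous of degree $-1/2$ and divergence free in $\mathcal D'(\R^2)$. For $0<\phi<\pi$ put $T:=\tan\frac\phi2$. The substitution $y=T\tan(\theta-\frac\phi2)$ gives
\[
\int_{\phi-\pi/2}^{\pi/2}\sqrt{\frac{\cos\theta}{\cos(\theta-\phi)}}\dd\theta
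=\int_{-1}^1\frac{1-y}{\sqrt{1-y^2}}\,\frac{T\dd y}{T^2+y^2}=\frac\pi{\sqrt{1+T^2}}=\pi\cos\frac\phi2\,.
\]
By symmetry and \eqref{eq:trace}, $\tr\Sigma=\tr\sigma_0$. The entries of a symmetric, trace free and divergence free field solve the Cauchy-Riemann equations. So $\Sigma-\sigma_0$ is smooth in $\R^2$, and it vanishes by homogeneity.
\end{proof}

Let $E\in L^2(\R^2;\R^{2\times2}_{\rm sym})$ have compact support. Its \emph{X-ray transform} is
\[
\X_\theta E(s):=\int_\R E(sn_\theta+t\xi_\theta)[\xi_\theta,\xi_\theta]\dd t\,.
\]
For $g\in L^2(\R)$ we set $\hat g(\rho):=\int g(s)e^{-i\rho s}\dd s$ and
\[
[g]^2:=\frac1{2\pi}\int_\R|\rho|\,|\hat g(\rho)|^2\dd\rho\,.
\]
This is the Dirichlet energy of the harmonic extension of $g$ to a half-plane.

\begin{lemma}\label{lem:xray}
We have $\displaystyle\int_{\R^2}W(E)\dd x\ge\frac1{2\pi}\int_I[\X_\theta E]^2\dd\theta$.
\end{lemma}

\begin{proof}
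The Fourier transform of $\X_\theta E$ at $\rho$ is $\hat E(\rho n_\theta)[\xi_\theta,\xi_\theta]$. Extend $W$ to complex matrices as a Hermitian form. By Plancherel's theorem in polar coordinates,
\[
\int_{\R^2}W(E)\dd x=\frac1{4\pi^2}\int_I\int_\R W\bigl(\hat E(\rho n_\theta)\bigr)|\rho|\dd\rho\dd\theta\,.
\]
Now apply \eqref{eq:W2} with $\xi=\xi_\theta$.
\end{proof}

\subsection{A problem on the real line}
For compactly supported $g\in H^{1/2}(\R)$ let
\[
q(g):=[g]^2-\int_0^\infty\frac{g(s)}{\sqrt s}\dd s\,.
\]
For a measurable set $S\subset\R$ that differs from $\R_-:=(-\infty,0)$ by a bounded set, let $\langle S\rangle:=\int(\one_S-\one_{\R_-})\dd s$ and
\[
m(S):=\langle S\rangle+\frac4\pi\inf\bigl\{q(g):\ \sqrt{s_-}+g(s)=0\text{ for a.e. }s\notin S\bigr\}\,.
\]
The inequality in the next lemma is the known minimality of the half-line solution of the thin one-phase problem. We prove it with a Weierstrass field of extremals (compare \cite{CEF}), because we also need the equality case.

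\begin{lemma}\label{lem:1d}
We have $m(S)\ge0$. If $m(S)=0$, then $S$ is a half-line up to a null set.
\end{lemma}

\begin{proof}
\emph{Step 1}. On $\mathbb H:=\{z=s+iy:y>0\}$ let $U_c:=\im\sqrt{z-c}$, for $c\in\R$. On the boundary, $U_0=\sqrt{s_-}$ and $\partial_yU_0=\frac12s_+^{-1/2}$. Let $G\in H^1(\mathbb H)$ have bounded support and trace $g$, and put $U:=U_0+G$. Then
\[
\int_{\mathbb H}\bigl(|\nabla U|^2-|\nabla U_0|^2\bigr)=\int_{\mathbb H}|\nabla G|^2-\int_0^\infty\frac{g}{\sqrt s}\dd s=:Q(G)\,.
\]
The infimum of $Q(G)$ for given $g$ is $q(g)$, as one sees by cutting off the harmonic extension, which is $O(|z|^{-1})$ at infinity. Define
\[
P(y,U):=\frac{(-2U^3,\ yU)}{y^2+4U^4}\,,\qquad
F(y,U):=\Bigl(-\frac14\log(y^2+4U^4),\ \frac12\arctan\frac{2U^2}y\Bigr)\,.
\]
The functions $0$ and $\pm U_c$ solve $\nabla U=P(y,U)$. Since $|P|^2=U^2/(y^2+4U^4)$, the chain rule gives, for every $U$,
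\[
\dive\bigl(F(y,U)\bigr)=2P\cdot\nabla U-|P|^2=|\nabla U|^2-|\nabla U-P(y,U)|^2\,.
\]
Subtract the same identity for $U_0$ and integrate over $\{y>\eta\}$. For a.e.\ $s$ we have $U(s,\cdot)\in H^1(0,1)$. As $\eta\to0$, the bounded quantity $F_2(\eta,U(s,\eta))$ tends to $\pi/4$ if $U(s,0)\ne0$. It tends to $0$ if $U(s,0)=0$, because then $U(s,\eta)^2/\eta\le\int_0^\eta|\partial_yU|^2\dd y$. Hence
\begin{equation}\label{eq:field}
Q(G)+\frac\pi4\bigl\langle\{U(\cdot,0)\ne0\}\bigr\rangle=\int_{\mathbb H}|\nabla U-P(y,U)|^2\,.
\end{equation}
This proves that $m(S)\ge0$.

\emph{Step 2}. Let $m(S)=0$. Take $G_k$ as above, with $U_0+G_k=0$ on $\R\setminus S$ and $Q(G_k)\to-\frac\pi4\langle S\rangle$. This is a minimizing sequence in an affine space, so $\nabla G_k$ is a Cauchy sequence in $L^2(\mathbb H)$ by the parallelogram identity. The traces vanish on a fixed half-line $(R,\infty)$. Thus $G_k\to G$ in $H^1$ of bounded sets, $\nabla G\in L^2(\mathbb H)$, and $Q(G)=-\frac\pi4\langle S\rangle$.

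By \eqref{eq:field}, $U:=U_0+G$ solves $\nabla U=P(y,U)$ in $\mathbb H$. A solution of this system is smooth and is determined by its value at one point. Hence $U$ is $0$ or $\pm U_c$, and $\nabla G\in L^2$ forces $U=U_c$. In particular $(-\infty,c)\subset S$ up to a null set. Finally $G=O(|z|^{-1/2})$ at infinity. Applying \eqref{eq:field} to cut-offs of $G$ at large radii, we get $Q(G)\ge-\frac\pi4c$. So $\langle S\rangle\le c$, and $S=(-\infty,c)$ up to a null set.
\end{proof}

\section{First and second variation}\label{sec:var}

This section is needed only for the regularity results. As in the scalar theory \cite{AM,DFG}, we straighten the crack in logarithmic coordinates and use variations that move the tip.

\begin{definition}
A minimizer $(u,K)$ in $\Omega\supset\overline B_{e^b}$ is \emph{regular in $[a,b]$} if
\[
K\cap\{e^a\le|x|\le e^b\}=\{-e^{t+i\vartheta(t)}:a\le t\le b\}
\]
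for a smooth function $\vartheta$, and $u$ is smooth up to both sides of this arc.
\end{definition}

Nothing is assumed on $K\cap B_{e^a}$. Variations of $u$ show that $\dive\sigma=0$ in $\mathcal D'(\Omega)$ and that $\sigma\nu=0$ on both sides of the arc, $\nu$ being its normal. Thus $\sigma=\cof D^2\psi$ for some $\psi\in H^2(B_{e^b})$, which is biharmonic off $K$ and has constant gradient along the arc. We subtract an affine function so that $\psi=0$ and $\nabla\psi=0$ on the arc. For $|\phi|\le\pi$ we set
\[
f(t,\phi):=e^{-3t/2}\psi\bigl(e^{t+i(\phi+\vartheta(t))}\bigr)\,,\qquad h:=f-f_0\,,\qquad\omega:=\vartheta'\,.
\]
With $D_\omega:=\partial_t-\omega\partial_\phi$, let
\[
L_\omega:=\bigl((D_\omega-\tfrac12)^2+\partial_\phi^2\bigr)\bigl((D_\omega+\tfrac32)^2+\partial_\phi^2\bigr)\,.
\]

\begin{proposition}
Let $(u,K)$ be regular in $[a,b]$. Denote by $\kappa$ the curvature of the arc and by $\tau$ its outward unit tangent. Then, for $t\in(a,b)$ and $r=e^t$,
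\begin{gather}
L_\omega f=0\,,\qquad f=\partial_\phi f=0\ \text{ at }\phi=\pm\pi\,,\label{eq:EL1}\\
e^t\kappa=\frac{\omega'+\omega+\omega^3}{(1+\omega^2)^{3/2}}=(1+\omega^2)^2\bigl(h_{\phi\phi}(t,\pi)^2-h_{\phi\phi}(t,-\pi)^2\bigr)\,,\label{eq:EL2}\\
\mathcal J(r)+\tau=0\,,\qquad\mathcal J(r):=\int_{\partial B_r}\bigl(W(e(u))\,\mathrm{Id}-2Du^T\sigma\bigr)\frac xr\dd\Ha^1\,.\label{eq:EL3}
\end{gather}
\end{proposition}

\begin{proof}
Equation \eqref{eq:EL1} is $\Delta^2\psi=0$ in the new variables. Let $X$ be a smooth compactly supported vector field such that $DX$ is supported in the annulus. Transporting the pair by $\mathrm{Id}+\epsilon X$ gives
\begin{equation}\label{eq:inner}
\int\bigl(W(e(u))\dive X-2\sigma:(Du\,DX)\bigr)\dd x+\int_K\dive_KX\dd\Ha^1=0\,.
\end{equation}
Fields supported in the annulus show that $\kappa$ is the jump of $W(e(u))$ across the arc. There the stress is uniaxial, so
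\[
W(e(u))=(\Delta\psi)^2=e^{-t}(1+\omega^2)^2f_{\phi\phi}^2\,.
\]
Since $f_0''(\pm\pi)=0$, we obtain \eqref{eq:EL2}. For \eqref{eq:EL3}, take $X=\zeta(|x|)e_j$ and let $\zeta$ tend to $\one_{[0,r]}$. These fields act on the inner ball by translations, so no regularity is needed there.
\end{proof}

If $K=K_0$ and $\psi=k_0\psi_0+k_1\psi_1$, the classical evaluation of the vector $J$-integral \cite{Che} reads, in our normalization,
\begin{equation}\label{eq:J}
\mathcal J=(k_0^2+k_1^2,\ 2k_0k_1)\,.
\end{equation}

\begin{remark}\label{rem:J}
Along $\partial B_r$, the skew part of $Du$ is obtained from $D^3\psi$ by integration. The constant of integration does not affect $\mathcal J$, because $\int_{\partial B_r}\sigma x\dd\Ha^1=0$. Hence, in the frame rotated by $\vartheta(t)$, the vector $\mathcal J+\tau$ is a smooth function of $f$, $\omega$ and their derivatives up to order three on $\{t\}\times[-\pi,\pi]$. By scaling, this function does not depend on $t$.
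\end{remark}

The next statement is contained in \cite[Theorem 5]{LLN}, where the sliding mode is excluded by kinking the crack. We give a direct proof by second variation.

\begin{proposition}\label{prop:half}
A global minimizer whose crack is a half-line is a crack-tip.
\end{proposition}

\begin{proof}
Let $K=K_0$. Cutting along $\partial B_r$ gives $\int_{B_r}W(e(u))\le2\pi r$, so $|\psi|\le Cr^{3/2}$ by the Poincar\'e and Sobolev inequalities. By Lemma~\ref{lem:liou}, $\psi=k_0\psi_0+k_1\psi_1$. By \eqref{eq:EL3} and \eqref{eq:J}, $\psi$ is $\pm\psi_0$ or $\pm\psi_1$. It remains to exclude $\psi=\psi_1$.

In that case $\sigma^\pm=\pm(\pi r)^{-1/2}e_1\otimes e_1$ on the two sides of $K_0$. Moreover $\partial_2W(e(u))=0$ there, since $e(u)$ is diagonal and $\partial_2\sigma_{22}=\partial_2\tr\sigma=0$. Let $\eta\in C^\infty_c(\R)$ and $b\in\R$. Define
\[
\varphi:=\sqrt r\,\eta(\log r)\,,\qquad v:=g(\log r)e_1+g'(\log r)V(\phi)\,,
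\]
where $g'=b\eta$ and $g=0$ near $+\infty$. By the equality case in \eqref{eq:W2}, we can choose $V:[-\pi,\pi]\to\R^2$ so that
\[
W\bigl(\sym(e_1\otimes e_r+V'\otimes e_\phi)\bigr)=\cos^2\phi\,.
\]
Replace $K_0$ by the graph $x_2=\epsilon\varphi(-x_1)$, and $u$ by $u+\epsilon v$, extended smoothly from each side. The coefficient of $\epsilon^2$ in the energy is
\begin{multline*}
\int W(e(v))\dd x-2\int_{K_0}\varphi\,\bigl(\sigma^+:e(v)^+-\sigma^-:e(v)^-\bigr)\dd\Ha^1+\frac12\int_0^\infty(\varphi')^2\dd r\\
=\Bigl(\pi b^2+\frac{4b}{\sqrt\pi}+\frac18\Bigr)\int_\R\eta^2+C_b\int_\R(\eta')^2\,.
\end{multline*}
For $b=-2\pi^{-3/2}$ the bracket equals $\frac18-\frac4{\pi^2}<0$. Dilating $\eta$ makes the whole expression negative, against minimality.
\end{proof}

\section{A global minimality result}\label{sec:min}

For a competitor $(v,L)$ of $(u_0,K_0)$ in a ball $B$, we write
\[
\Exc(v,L):=\G(v,L;B)-\G(u_0,K_0;B)\,.
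\]
This number does not change if $B$ is enlarged.

\begin{theorem}\label{thm:min2}
The crack-tip $(u_0,K_0)$ is an absolute minimizer in $\R^2$. Moreover, $\Exc(v,L)=0$ only if $(v,L)=(u_0,K_0)$.
\end{theorem}

\begin{theorem}\label{thm:min3}
Let $N=3$ and $0\le p\le1/3$. Then the displacement $(u_0(x_1,x_2),0)$, with the crack $K_0\times\R$, is an absolute minimizer in $\R^3$.
\end{theorem}

\emph{Heuristics}. By Lemma~\ref{lem:waves}, the stress of the crack-tip is that of a net of strings in tension, one on each line that misses the crack. A competitor can relax a string only by cutting it. Lemma~\ref{lem:1d} shows that the energy gained in the direction $\xi_\theta$ is at most $\frac2\pi|e_2\cdot\xi_\theta|$ times the measure of the newly cut strings. A unit of crack with normal $\nu$ cuts an amount $|\nu\cdot\xi_\theta|$ of them. By the Cauchy-Schwarz inequality, the total gain is largest for $\nu=\pm e_2$, when it exactly pays for the length.

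\subsection{The main estimate}
Let $(v,L)$ be a competitor and let $J$ be the rectifiable part of $L$. We denote by $\nu=(\nu_1,\nu_2)$ its normal, and we set
\[
M_\theta(s):=\#(J\cap l_{\theta,s})\,,\qquad S_\theta:=\{s:M_\theta(s)\ge1\}\,.
\]

\begin{proposition}\label{prop:main}
We have
\[
\Exc(v,L)\ge\Ha^1(L\setminus J)+\frac18\int_J\nu_1^2\dd\Ha^1+\frac2\pi\int_I^*\Bigl(m(S_\theta)+\int_{S_\theta}(M_\theta-1)\dd s\Bigr)\cos\theta\dd\theta\,,
\]
where $\int^*$ is the upper integral. All the terms on the right are non-negative and depend only on $L$.
\end{proposition}

\begin{proof}
The field $E:=e(v)-e(u_0)$, defined a.e., is square integrable and compactly supported. Put
\[
a_\theta:=4\sqrt{\cos\theta/\pi}\,,\qquad g_\theta:=-a_\theta^{-1}\X_\theta E\,.
\]
By Lemma~\ref{lem:xray}, for a.e.\ $\theta$ the function $g_\theta$ is in $H^{1/2}(\R)$, and it has compact support.

\emph{Step 1: the constraint}. For every direction $\xi$, almost every line parallel to $\xi$ meets $L$ in a locally finite set, and $v\cdot\xi$ is piecewise $H^1$ on it. So $v$ belongs locally to the space $GSBD$. Its jump set is rectifiable, hence contained in $J$ up to a null set. By the slicing theorems \cite[Theorems 8.1 and 9.1]{DM}, on almost every line parallel to $\xi$ that misses $J$, the function $v\cdot\xi$ is locally absolutely continuous with derivative $e(v)[\xi,\xi]$.

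For $s<0$ the line $l_{\theta,s}$ crosses $K_0$ upwards at $x_1=s/\cos\theta$, and for $s>0$ it misses $K_0$. By \eqref{eq:jump}, the jump of $u_0\cdot\xi_\theta$ along it is $a_\theta\sqrt{s_-}$. Since $v-u_0$ has compact support, $\X_\theta E(s)=a_\theta\sqrt{s_-}$ for a.e.\ $s\notin S_\theta$. That is,
\begin{equation}\label{eq:constraint}
\sqrt{s_-}+g_\theta(s)=0\qquad\text{for a.e. }s\notin S_\theta\,.
\end{equation}

\emph{Step 2: the elastic energy}. By Lemma~\ref{lem:waves} and Fubini's theorem,
\[
2\int\sigma_0:E\dd x=-\frac8{\pi^2}\int_I\cos\theta\int_0^\infty\frac{g_\theta(s)}{\sqrt s}\dd s\dd\theta\,.
\]
Since $a_\theta^2/(2\pi)=8\cos\theta/\pi^2$, Lemma~\ref{lem:xray} yields
\begin{equation}\label{eq:bulk}
\int_B\bigl(W(e(v))-W(e(u_0))\bigr)\dd x=\int\bigl(W(E)+2\sigma_0:E\bigr)\dd x\ge\frac2\pi\int_I\frac4\pi q(g_\theta)\cos\theta\dd\theta\,.
\end{equation}

\emph{Step 3: the length}. By the area formula,
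\[
\int_\R(M_\theta-\one_{\R_-})\dd s=\int_{J\cap B}|\nu\cdot\xi_\theta|\dd\Ha^1-\Ha^1(K_0\cap B)\cos\theta\,.
\]
We multiply by $\frac2\pi\cos\theta$ and integrate over $I$:
\begin{equation}\label{eq:length}
\int_{J\cap B}\gamma(\nu)\dd\Ha^1-\Ha^1(K_0\cap B)=\frac2\pi\int_I\cos\theta\int_\R(M_\theta-\one_{\R_-})\dd s\dd\theta\,,
\end{equation}
where
\[
\gamma(\nu):=\frac2\pi\int_I|\nu\cdot\xi_\theta|\cos\theta\dd\theta=1-\frac1\pi\int_I\bigl(|\nu\cdot\xi_\theta|-\cos\theta\bigr)^2\dd\theta\,.
\]
If $\nu=(-\sin\alpha,\cos\alpha)$, then
\[
\bigl||\nu\cdot\xi_\theta|-\cos\theta\bigr|\ge\tfrac12\bigl|\cos^2(\theta-\alpha)-\cos^2\theta\bigr|=\tfrac12|\sin\alpha\,\sin(2\theta-\alpha)|\,.
\]
Hence $1-\gamma(\nu)\ge\nu_1^2/8$.

\emph{Step 4: conclusion}. Add \eqref{eq:bulk} and \eqref{eq:length}. The claim follows because, by \eqref{eq:constraint} and the definition of $m$,
\[
\frac4\pi q(g_\theta)+\int_\R(M_\theta-\one_{\R_-})\dd s\ge m(S_\theta)+\int_{S_\theta}(M_\theta-1)\dd s\,,
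\]
and $m(S_\theta)\ge0$ by Lemma~\ref{lem:1d}.
\end{proof}

\begin{remark}
The same proof applies to the weak formulation, in which $v\in GSBD^2$ and $L=J$ is its jump set, not necessarily closed.
\end{remark}

\begin{corollary}\label{cor:zero}
Let $(v_k,L)$ be competitors for $(u_0,K_0)$, in possibly different balls but with the same crack. If $\Exc(v_k,L)\to0$, then $L$ is a half-line of the $x_1$-axis.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:main}, $L$ is rectifiable and $\nu=\pm e_2$ a.e. Moreover, for a.e.\ $\theta$ we have $m(S_\theta)=0$ and $M_\theta\le1$ a.e.

Suppose that the bounded set $L\cap\{x_2>\delta\}$ has positive length for some $\delta>0$. For $\theta$ close to $-\pi/2$, each line $l_{\theta,s}$ through this set also meets $K_0$ far away, where $L$ and $K_0$ agree. By the area formula, the corresponding values of $s$ have positive measure. This contradicts $M_\theta\le1$. The same argument applies below the axis, so $L$ lies on the $x_1$-axis. Then $S_\theta$ is a dilation of $L$, and we conclude by Lemma~\ref{lem:1d} and the admissibility of $L$.
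\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:min2}]
Proposition~\ref{prop:main} gives $\Exc(v,L)\ge0$. If equality holds, then $L=(-\infty,c]\times\{0\}$ by Corollary~\ref{cor:zero}, and $(v,L)$ is itself a minimizer. Thus $v$ solves the Lam\'e system, and is analytic, in the upper and in the lower half-plane. It agrees with $u_0$ outside a ball, so $v=u_0$. Comparing lengths gives $c=0$.
\end{proof}

\subsection{The crack front in three dimensions}
In plane strain the stress has a component along the front, which transversal cracks can release. For this reason Theorem~\ref{thm:min3} does not follow from Theorem~\ref{thm:min2} by slicing when $p\ne0$, and we need inclined lines.

\begin{proof}[Proof of Theorem~\ref{thm:min3}]
Consider the probability measures on $\R$
\[
\varrho_1:=\frac8{3\pi}\frac{\dd b}{(1+b^2)^3}\,,\qquad\varrho:=(1-3p)\delta_0+3p\,\varrho_1\,.
\]
They are even, and $\int b^2\dd\varrho_1=1/3$, so $\int b^2\dd\varrho=p$. We view $n_\theta,\xi_\theta$ as vectors of $\R^3$ and put $\xi:=\xi_\theta+be_3$. By Lemma~\ref{lem:waves}, the three-dimensional stress is
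\begin{equation}\label{eq:waves3}
\sigma_0+p(\tr\sigma_0)\,e_3\otimes e_3=\pi^{-3/2}\int_I\int_\R\sqrt{\cos\theta}\,(x\cdot n_\theta)_+^{-1/2}\,\xi\otimes\xi\dd\varrho(b)\dd\theta\,.
\end{equation}
Given a competitor $(v,L)$ in a ball $B$, define $E$ and $J$ as before, and let
\[
\X_{\theta,b}E(s,\zeta):=\int_\R E(sn_\theta+\zeta e_3+t\xi)[\xi,\xi]\dd t\,.
\]
The coordinates $(s,\zeta,t)$ preserve volume.

\emph{Step 1}. We claim that
\begin{equation}\label{eq:xray3}
\frac1{2\pi}\int_I\int_\R\int_\R[\X_{\theta,b}E(\cdot,\zeta)]^2\dd\zeta\dd\varrho(b)\dd\theta\le\int_{\R^3}W(E)\dd x\,.
\end{equation}
The Fourier transform of $\X_{\theta,b}E$ at $(\rho,k_3)$ is $\hat E(k)[\xi,\xi]$, where
\[
k=\rho n_\theta+k_3(e_3-b\xi_\theta)\in\xi^\perp\,.
\]
So the left-hand side of \eqref{eq:xray3} is $(2\pi)^{-3}T(\varrho)$, with
\[
T(\varrho):=\int|\rho|\,\bigl|\hat E(k)[\xi,\xi]\bigr|^2\dd\rho\dd k_3\dd\varrho(b)\dd\theta\,.
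\]
Let $A(k)$ be the restriction of $\hat E(k)$ to $k^\perp$. Cylindrical coordinates give $T(\delta_0)\le\int|A|^2\dd k$.

For $\varrho_1$, the vector $\eta:=\xi/|\xi|$ runs over a hemisphere, with area element $|\xi|^{-3}\dd b\dd\theta$. The area element of $\xi^\perp$ is $|\xi|\dd\rho\dd k_3$, and $|\rho|\le|k|$. Therefore
\begin{align*}
T(\varrho_1)&\le\frac4{3\pi}\int_{\mathbb S^2}\int_{\eta^\perp}|k|\,\bigl|\hat E(k)[\eta,\eta]\bigr|^2\dd\Ha^2(k)\dd\Ha^2(\eta)\\
&=\frac4{3\pi}\int_{\R^3}\int_{\mathbb S^2\cap k^\perp}\bigl|A(k)[\eta,\eta]\bigr|^2\dd\Ha^1(\eta)\dd k
=\frac13\int_{\R^3}\bigl(2|A|^2+|\tr A|^2\bigr)\dd k\,.
\end{align*}
Hence $T(\varrho)\le\int\bigl((1-p)|A|^2+p|\tr A|^2\bigr)\dd k$, and \eqref{eq:xray3} follows from \eqref{eq:W3}.

\emph{Step 2}. Let $M_{\theta,b}(s,\zeta)$ be the number of points of $J$ on the line $sn_\theta+\zeta e_3+\R\xi$. The jump of $u_0\cdot\xi$ along this line is again $a_\theta\sqrt{s_-}$. So $-a_\theta^{-1}\X_{\theta,b}E(\cdot,\zeta)$ satisfies \eqref{eq:constraint} a.e.\ on $\{M_{\theta,b}=0\}$. By \eqref{eq:waves3}, \eqref{eq:xray3} and Lemma~\ref{lem:1d}, exactly as in \eqref{eq:bulk},
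\begin{align*}
\int_B\bigl(W(e(v))-W(e(u_0))\bigr)\dd x&\ge-\frac2\pi\int\bigl(M_{\theta,b}(s,\zeta)-\one_{\R_-}(s)\bigr)\cos\theta\dd s\dd\zeta\dd\varrho(b)\dd\theta\\
&=\Ha^2\bigl((K_0\times\R)\cap B\bigr)-\int_{J\cap B}\gamma_3(\nu)\dd\Ha^2\,.
\end{align*}
The equality is the area formula, with
\[
\gamma_3(\nu):=\frac2\pi\int|\nu\cdot\xi|\cos\theta\dd\varrho\dd\theta\le\Bigl(\frac2\pi\int(\nu\cdot\xi)^2\dd\varrho\dd\theta\Bigr)^{1/2}=\bigl(\nu_1^2+\nu_2^2+2p\nu_3^2\bigr)^{1/2}\,.
\]
Since $\gamma_3\le1$, the proof is complete.
\end{proof}

\section{Regularity up to the tip}\label{sec:reg}

We return to the plane. The constants $\varepsilon_0$ and $c$ below depend only on $\A$.

\begin{theorem}\label{thm:reg}
There exist $\varepsilon_0,c>0$ with the following property. Let $(u,K)$ be a minimizer in $\Omega\supset B_{r_0}(x_0)$ with $\beta(x_0,r_0)\le\varepsilon_0$. Then there is $\bar x\in B_{cr_0/2}(x_0)$ such that:
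\begin{itemize}
\item[(i)] $K\cap B_{cr_0}(\bar x)$ is a single arc joining $\bar x$ to the boundary, smooth away from $\bar x$;
\item[(ii)] the arc is of class $C^{2,s}$ up to $\bar x$ for every $s<1/2$, and its curvature vanishes at $\bar x$;
\item[(iii)] the blow-up of $(u,K)$ at $\bar x$ is a crack-tip, unique up to the addition of a rigid motion.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:rig}
A global minimizer with $\liminf_{r\to\infty}\beta(0,r)<\varepsilon_0$ is a crack-tip.
\end{theorem}

We first study the annuli on which $\beta$ is small. Then we prove a weaker form of Theorem~\ref{thm:rig} and use it to propagate the smallness of $\beta$ to all smaller scales. This passage from rigidity to regularity is modelled on the scalar theory \cite{BD,Dav}.

\subsection{Decay in annuli}
For a minimizer that is regular in $[a,b]$, put
\[
\Lambda(t):=|\omega(t)|+\|h(t,\cdot)\|_{C^2([-\pi,\pi])}\,.
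\]
We call it \emph{$\delta$-close to a tip in $[a,b]$} if, possibly after replacing $u$ by $-u$, we have $\Lambda\le\delta$ on $[a,b]$, and $h$, $\omega$ and their derivatives up to order six are bounded by $1$ there. For small $\delta$ the choice of sign is the same on overlapping intervals.

\begin{lemma}\label{lem:scale}
For every $\delta>0$ there exist $\varepsilon>0$ and $R>3$ such that any minimizer in $\Omega\supset B_{Rr}$ with $\beta(0,Rr)\le\varepsilon$ is $\delta$-close to a tip in $[\log r-1,\log r+1]$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $(u_k,K_k)$ with $r=1$, $R=k$ and $\varepsilon=k^{-2}$. By Theorem~\ref{thm:known}(i), after rotations a subsequence converges to a global minimizer with crack $K_0$. The complement of $K_0$ is connected. By Proposition~\ref{prop:half} we may thus assume, after changing sign and subtracting one rigid motion from each $u_k$, that $u_k\to u_0$ locally smoothly in $\R^2\setminus K_0$.

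Fix $x\in K_0\setminus\{0\}$ and $x_k\in K_k$ with $x_k\to x$. By \eqref{eq:jump}, the normalized jump of $u_0$ in $B_\rho(x)$ tends to infinity as $\rho\to0$. For fixed small $\rho$, the flatness of $K_k$ in $B_\rho(x_k)$ tends to zero. By Korn's inequality, $u_k$ is bounded in $H^1$ of the two caps that define the normalized jump, so these jumps converge to that of $u_0$.

By Lemma~\ref{lem:abs} and Theorem~\ref{thm:known}(iii), near $x$ the sets $K_k$ are graphs bounded in $C^{1,1/4}$. The Schauder estimates for the traction problem bound $u_k$ in $C^{1,1/4}$ on each side. By \eqref{eq:inner}, the curvature of $K_k$ is the jump of $W(e(u_k))$, so the graphs are bounded in $C^{2,1/4}$. Iterating gives bounds of every order. Thus, on $\{e^{-1}\le|x|\le e\}$, the cracks and the displacements converge smoothly, up to both sides of the crack. So $h_k\to0$ and $\omega_k\to0$ smoothly, a contradiction.
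\end{proof}

If $(u,K)$ is $\delta$-close to a tip in $[t-2,t+2]$, then
\begin{equation}\label{eq:schauder}
\|\omega\|_{C^5([t-1,t+1])}+\|h\|_{C^5([t-1,t+1]\times[-\pi,\pi])}\le C\sup_{[t-2,t+2]}\Lambda\,.
\end{equation}
Indeed, $\|h_{\phi\phi}^2\|_{C^4}\le C\|h_{\phi\phi}\|_{C^0}\|h\|_{C^6}$ by interpolation. So \eqref{eq:EL2} gives the bound for $\omega$ on the whole of $[t-2,t+2]$. The bound for $h$ follows from the Schauder estimates \cite{ADN} for the clamped problem $L_\omega h=(L_0-L_\omega)f_0$.

The next result is a three annuli estimate in the spirit of \cite{Sim}.

\begin{proposition}\label{prop:decay}
For every $\alpha\in(0,\frac12)$ there exist $\delta_\alpha,C_\alpha>0$ such that a minimizer which is $\delta_\alpha$-close to a tip in $[a,b]$ satisfies
\[
\Lambda(t)\le C_\alpha\bigl(e^{-\alpha(b-t)}+e^{-\frac34(t-a)}\bigr)\qquad\text{for }t\in[a,b]\,.
\]
\end{proposition}

\begin{proof}
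\emph{Step 1}. Let $w(s):=\min\{e^{-\alpha s},e^{3s/4}\}$. We claim that there are $T$ and $\delta$ such that $\delta$-closeness in $[t-T,t+T]$ implies
\begin{equation}\label{eq:three}
\Lambda(t)\le\frac12\sup_{|s|\le T}w(s)\Lambda(t+s)\,.
\end{equation}
Otherwise, take counterexamples with $t=0$, $T=k$ and $\delta=1/k$. By \eqref{eq:schauder}, a subsequence of $(h_k,\omega_k)/\Lambda_k(0)$ converges in $C^4_{\rm loc}$ to a non-zero pair $(\bar h,\bar\omega)$, defined for all $t\in\R$, with $|\bar h|+|\bar\omega|\le2/w$.

The right-hand side of \eqref{eq:EL2} is quadratic in $h$, so $\bar\omega'+\bar\omega=0$. The bound at $-\infty$ gives $\bar\omega=0$. Then \eqref{eq:EL1} gives $L_0\bar h=0$, with clamped boundary conditions. By Lemma~\ref{lem:liou}, applied to $r^{3/2}\bar h$, and since $\alpha<\frac12$, we get $\bar h=k_0f_0+k_1f_1$. By Remark~\ref{rem:J} we may also linearize \eqref{eq:EL3}, and by \eqref{eq:J} the result is $(2k_0,2k_1)=0$. So $\bar h=0$, a contradiction.

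\emph{Step 2}. Let $Y(t):=e^{-\alpha(b-t)}+e^{-\frac34(t-a)}$, so that $w(s)Y(t+s)\le Y(t)$. If the maximum of $\Lambda/Y$ on $[a,b]$ is positive, then by \eqref{eq:three} it is attained within distance $T$ of an endpoint. It is therefore at most $\delta e^T$.
\end{proof}

From now on $\varepsilon_1$ and $R_1$ are the constants of Lemma~\ref{lem:scale} for $\delta=\delta_{1/4}$. We take $\varepsilon_1\le1/10$ so small that Lemma~\ref{lem:abs} applies as well.

\subsection{Rigidity}

\begin{proposition}\label{prop:rig}
A global minimizer with $\limsup_{r\to\infty}\beta(0,r)<\varepsilon_1$ is a crack-tip.
\end{proposition}

\begin{proof}
\emph{Step 1: behaviour at infinity}. The pair is an absolute minimizer by Lemma~\ref{lem:abs}. By Lemma~\ref{lem:scale}, it is $\delta_{1/4}$-close to a tip in $[a,b]$ for some $a$ and all $b$. Let $b\to\infty$ in Proposition~\ref{prop:decay} and use \eqref{eq:schauder}. We find that $h$, $\omega$ and their derivatives up to order five are $O(e^{-3t/4})$. After a rotation, the same is true of $\vartheta$.

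\emph{Step 2: exchange of the two inner parts}. Let $A:=B_2\setminus\overline B_1$. For $Z=(w,\varphi)$, with $w\in W^{1,\infty}(A\setminus K_0;\R^2)$ and $\varphi\in C^1([1,2])$, put $\Psi(x):=e^{i\varphi(|x|)}x$. Let $\mathcal E(Z)$ be the energy in $A$ of the pair
\begin{equation}\label{eq:pairZ}
\bigl((u_0+w)\circ\Psi^{-1},\ \Psi(K_0\cap A)\bigr)\,.
\end{equation}
A change of variables and a Taylor expansion give, for small $Z$,
\begin{equation}\label{eq:taylor}
\mathcal E(Z)=\mathcal E(0)+\mathcal E'(Z)+O\bigl(\|Z\|_{W^{1,\infty}}^2\bigr)\,,
\end{equation}
where $\mathcal E'$ is linear.

Let $(u^R,K^R)$ be the rescaling of $(u,K)$ by a large factor $R$. The strain and the second derivatives of a displacement are linear functions of $D^2\psi$ and $D^3\psi$ respectively. So Step 1 and an integration in the slit annulus show that, after subtracting a rigid motion from $u^R$, this pair has the form \eqref{eq:pairZ} in $A$, with $\|Z\|_{W^{1,\infty}}\le CR^{-3/4}$.

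Fix a radial cut-off $\chi$, equal to $1$ near $\partial B_1$ and to $0$ near $\partial B_2$. Define two pairs as follows:
\begin{itemize}
\item $(v,L)$ is $(u^R,K^R)$ in $\overline B_1$, is given by $\chi Z$ in $A$, and is $(u_0,K_0)$ outside $B_2$;
\item $(v',L')$ is $(u_0,K_0)$ in $\overline B_1$, is given by $(1-\chi)Z$ in $A$, and is $(u^R,K^R)$ outside $B_2$.
\end{itemize}
When we add their energies, the linear terms of \eqref{eq:taylor} sum to $\mathcal E'(Z)$. Thus
\[
\G(v,L;B_2)+\G(v',L';B_2)\le\G(u_0,K_0;B_2)+\G(u^R,K^R;B_2)+CR^{-3/2}\,.
\]
Since $(v',L')$ is a competitor for $(u^R,K^R)$, we get $\Exc(v,L)\le CR^{-3/2}$. Scaling back, we obtain competitors $(v_R,L_R)$ for $(u_0,K_0)$ with
\begin{equation}\label{eq:small}
L_R\cap B_R=K\cap B_R\,,\qquad\Exc(v_R,L_R)\le CR^{-1/2}\,.
\end{equation}

\emph{Step 3: conclusion}. By \eqref{eq:small} and Proposition~\ref{prop:main}, $K$ is rectifiable and $\nu_1=0$ a.e.\ on it. In particular its unbounded arc is a horizontal half-line. Translate the pair so that this half-line lies on the $x_1$-axis. By \eqref{eq:shift} the hypothesis is unchanged, so we may repeat Steps 1 and 2. Now $\vartheta=0$ for large $t$, and hence $L_R=K$ for all large $R$. By Corollary~\ref{cor:zero}, $K$ is a half-line, and Proposition~\ref{prop:half} applies.
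\end{proof}

\subsection{Proof of Theorems~\ref{thm:reg} and~\ref{thm:rig}}

\begin{proof}[Proof of Theorem~\ref{thm:reg}]
Let $\varepsilon:=\varepsilon_1/40$, $c:=1/(2R_1)$ and $r_j:=2^{-j}r_0$. We call $x_0,\dots,x_k$ a \emph{chain} if
\[
\beta(x_j,r_j)\le\varepsilon\quad(j\le k)\,,\qquad|x_{j+1}-x_j|\le2\varepsilon r_j\quad(j<k)\,.
\]
In a chain $|x_k-x_j|\le4\varepsilon r_j$. Using \eqref{eq:shift} with $r_j/4\le\rho\le r_j/2$, we get
\begin{equation}\label{eq:chain}
\beta(x_k,\rho)\le20\varepsilon\qquad\text{for }r_k/4\le\rho\le r_0/2\,.
\end{equation}

\emph{Step 1: long chains can be continued}. We claim that there is $k_*$, depending only on $\A$, such that a point can be added to every chain with $k\ge k_*$. Otherwise there are minimizers with arbitrarily long chains that cannot be continued. Rescale the last ball of each chain to $B_1$. By Theorem~\ref{thm:known}(i) and \eqref{eq:chain}, a subsequence converges to a global minimizer with $\beta(0,1)\le\varepsilon$ and $\beta(0,\rho)\le20\varepsilon<\varepsilon_1$ for $\rho\ge1$. By Proposition~\ref{prop:rig}, its crack is a half-line $H$. Call $y$ its endpoint.

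We may assume that $K_0$ realizes $\beta(0,1)$. Then $H$ passes within distance $\varepsilon$ of both $-e_1$ and $0$, and in $B_1$ it stays within distance $\varepsilon$ of $K_0$. This forces $y\in[-\varepsilon,\varepsilon]^2$, so $|y|<2\varepsilon$. Along the subsequence $\beta(y,\frac12)\to0$. Thus $y$ continues the chains, a contradiction.

\emph{Step 2: the arc}. Increase $k_*$ so that $4\varepsilon2^{-k_*}<c/2$, and set $\varepsilon_0:=2^{-k_*}\varepsilon$. Then $x_j:=x_0$, for $j\le k_*$, is a chain. By Step 1 it extends to an infinite one, which converges to a point $\bar x\in B_{cr_0/2}(x_0)$. As in \eqref{eq:chain},
\begin{equation}\label{eq:all}
\beta(\bar x,\rho)\le20\varepsilon\qquad\text{for all }\rho\le r_0/2\,.
\end{equation}
We may assume that $\bar x=0$ and $cr_0=1$. By Lemma~\ref{lem:scale}, the pair is $\delta_{1/4}$-close to a tip in $[a,0]$ for every $a<0$. This proves (i).

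Letting $a\to-\infty$ in Proposition~\ref{prop:decay} gives $\Lambda(t)\le Ce^{t/4}$. So the proposition applies near $-\infty$ with any $\alpha\in(\frac14,\frac12)$. By \eqref{eq:schauder}, $h$ and its derivatives up to order five are $O(e^{\alpha t})$. Then \eqref{eq:EL2} reads $\omega'+(1+\omega^2)\omega=O(e^{2\alpha t})$. Integrating from $-\infty$, and then differentiating the equation, we see that $\omega$ and its derivatives up to order four are $O(e^{2\alpha t})$. In particular $\vartheta$ has a limit and $f\to f_0$ as $t\to-\infty$. This proves (iii).

\emph{Step 3: the curvature}. Let $\chi(t)$ be a cut-off, equal to $1$ for $t\le-4$ and to $0$ for $t\ge-3$. Since $L_0h=(L_0-L_\omega)f$, the function $F:=L_0(\chi h)$ and its gradient are $O(e^{2\alpha t})$, and they vanish for $t\ge-3$. Fix $\alpha'\in(\frac12,2\alpha)$. By Lemma~\ref{lem:kond} and the Schauder estimates, there is a clamped solution of $L_0\tilde h=F$ which is $O(e^{\alpha't})$ together with its derivatives up to order four. We apply Lemma~\ref{lem:liou} to $r^{3/2}(\chi h-\tilde h)$. Since $\chi h-\tilde h\to0$ at $-\infty$, we find
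\[
h=Te^{t/2}\sin^2\phi+\tilde h\qquad\text{for }t\le-4\,,
\]
with $T\in\R$. The first term contributes the same amount $2Te^{t/2}$ to $h_{\phi\phi}$ at $\phi=\pi$ and at $\phi=-\pi$, so its square cancels in \eqref{eq:EL2}. Therefore
\[
|\kappa|+r\Bigl|\frac{\mathrm d\kappa}{\mathrm dr}\Bigr|\le Cr^{\alpha'-\frac12}\,.
\]
Since $\alpha'$ can be taken arbitrarily close to $1$, this proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rig}]
Apply Theorem~\ref{thm:reg} in balls $B_{\rho_k}$ with $\rho_k\to\infty$, and call $\bar x_k$ the tips. The balls $B_{c\rho_k}(\bar x_k)$ contain $B_{c\rho_k/2}$, and each contains only one endpoint of $K$. Hence $\bar x_k=\bar x_1$ for large $k$. By \eqref{eq:all}, $\beta(\bar x_1,\rho)\le\varepsilon_1/2$ for every $\rho>0$, and Proposition~\ref{prop:rig} concludes the proof.
\end{proof}

\section{Application}\label{sec:app}

\subsection{Connected cracks}
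By \cite[Theorem 5]{LLN}, a planar global minimizer with non-empty connected crack is a line or a triple point with piecewise rigid displacement, or a crack-tip. The first two were known to be minimizers. Theorem~\ref{thm:min2} shows that the list is exact. Theorem~\ref{thm:reg} applies at every point where some blow-up is a crack-tip. In particular, all the tips in \cite[Theorem 6]{LLN} are endpoints of $C^2$ arcs.

\subsection{Energy released by cracks of arbitrary shape}
Energy release rates for general crack increments were studied in \cite{CFM,BCL}. In the opening mode we obtain the sharp bound, with no restriction on the topology of the increment.

\begin{proposition}
Let $k\in\R$, and let $(v,L)$ be a competitor for $(ku_0,K_0)$ in a ball $B$, with $L\supset K_0$. Then
\[
\int_B\bigl(W(e(ku_0))-W(e(v))\bigr)\dd x\le k^2\,\Ha^1(L\setminus K_0)\,.
\]
\end{proposition}

\begin{proof}
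The case $k=0$ is trivial. Otherwise apply Theorem~\ref{thm:min2} to $(v/k,L)$.
\end{proof}

By \eqref{eq:J}, $k^2$ is the classical release rate of the straight extension. So no kink, branching or family of detached cracks releases more energy per unit length. The same method applies to Griffith's original problem of a flaw under uniform tension.

\begin{proposition}
Let $u_\infty$ be linear, with $\A e(u_\infty)=T\,\mathrm{Id}$, and let $(v,L)$ be a competitor for $(u_\infty,\emptyset)$ in a ball $B\subset\R^2$. Then
\[
\int_B\bigl(W(e(u_\infty))-W(e(v))\bigr)\dd x\le\frac\pi2\,T^2\,\Ha^1(L)^2\,.
\]
\end{proposition}

The right-hand side is the classical energy release of a segment of length $\Ha^1(L)$ in the whole plane, so the bound is sharp.

\begin{proof}
Let $E:=e(v)-e(u_\infty)$ and $g_\theta:=-\X_\theta E$. As in \eqref{eq:constraint}, $g_\theta=0$ a.e.\ outside $S_\theta$. Since $\mathrm{Id}=\frac2\pi\int_I\xi_\theta\otimes\xi_\theta\dd\theta$, Lemma~\ref{lem:xray} bounds the left-hand side by
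\[
\int_I\Bigl(\frac{4T}\pi\int_\R g_\theta\dd s-\frac1{2\pi}[g_\theta]^2\Bigr)\dd\theta\,.
\]
Symmetric rearrangement does not increase $[g]$, and $(-\partial_s^2)^{1/2}(a^2-s^2)_+^{1/2}=1$ on $(-a,a)$. By the Cauchy-Schwarz inequality, $(\int g_\theta)^2\le\frac\pi8|S_\theta|^2[g_\theta]^2$. So the integrand is at most $T^2|S_\theta|^2$. Finally $|S_\theta|\le\int_J|\nu\cdot\xi_\theta|\dd\Ha^1$, and Minkowski's inequality gives $\int_I|S_\theta|^2\dd\theta\le\frac\pi2\Ha^1(J)^2$.
\end{proof}

\section{Appendix}

\subsection{Results on elliptic problems}
The first lemma is a form of Williams' expansion \cite{Wil}.

\begin{lemma}\label{lem:liou}
Let $\psi$ be biharmonic in $\R^2\setminus K_0$ and smooth up to both sides of $K_0\setminus\{0\}$, with $\psi=0$ and $\nabla\psi=0$ there. Suppose that $|\psi|\le C(r^a+r^b)$, where $\frac12<a\le b<\frac52$. Then $\psi=k_0\psi_0+k_1\psi_1+Tx_2^2$ for some real constants.
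\end{lemma}

\begin{proof}
By the Schauder estimates, $|D^j\psi|\le C_j(r^{a-j}+r^{b-j})$. Let $\Phi$ be holomorphic in the slit plane with $\Delta\psi=4\re\Phi$. Then
\[
\Theta:=2\partial_z^2\psi+(z-\bar z)\Phi'
\]
is holomorphic too. On the slit $D^2\psi=\Delta\psi\,e_2\otimes e_2$, so $\Theta=-2\re\Phi$. Thus $\Theta$ is real there and $\Theta+2\Phi$ is imaginary. By Schwarz reflection in the variable $\sqrt z$, both $\Theta$ and $\Phi$ are Laurent series in $\sqrt z$. The bounds on $\Theta'$ and $\Phi'$ leave only the powers $z^{-1}$, $z^{-1/2}$ and $1$.

Integrating $D^2\psi$ along circles, starting from the slit, we write $\psi$ as a sum of terms $r^dF_d(\phi)$ with $d\in\{1,\frac32,2\}$. Each term is biharmonic and clamped, so
\[
(\partial_\phi^2+d^2)\bigl(\partial_\phi^2+(d-2)^2\bigr)F_d=0\,,\qquad F_d(\pm\pi)=F_d'(\pm\pi)=0\,.
\]
Solving these equations gives $F_1=0$, $F_{3/2}\in\mathrm{span}\{f_0,f_1\}$ and $F_2\in\R\sin^2\phi$.
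\end{proof}

\begin{lemma}\label{lem:kond}
Let $\frac12<\alpha<1$ and $e^{-\alpha t}F\in L^2(\R\times(-\pi,\pi))$. Then $L_0h=F$ has a solution with $h=\partial_\phi h=0$ at $\phi=\pm\pi$ and $e^{-\alpha t}h\in H^4(\R\times(-\pi,\pi))$.
\end{lemma}

\begin{proof}
By Kondrat'ev's theorem \cite{Kon}, it suffices that the homogeneous problem have no non-zero solution $e^{\zeta t}g(\phi)$ with $\re\zeta=\alpha$. This follows from Lemma~\ref{lem:liou}.
\end{proof}

\subsection{Results on planar minimizers}
Let $x\in K$ and $B_r(x)\subset\Omega$. The \emph{flatness} is the least $\eta$ such that $K\cap B_r(x)$ lies within distance $\eta r$ of a line through $x$. If $\eta\le\frac12$, removing this strip from the ball leaves two caps. Let $a^\pm$ be the rigid motions with the same mean value and the same mean skew gradient as $u$ on the caps. The \emph{normalized jump} is
\[
j:=r^{-1/2}\inf_{K\cap B_r(x)}|a^+-a^-|\,.
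\]

\begin{theorem}\label{thm:known}
There are constants $c_*,\varepsilon_*\in(0,1)$, depending only on $\A$, for which the following statements hold.
\begin{itemize}
\item[(i)] {\rm(\cite[Theorem 2.7 and Lemma 3.3]{LL})} Let $(u_k,K_k)$ be minimizers in open sets that exhaust $\R^2$. Then a subsequence converges to a global minimizer $(u,K)$. This means that $K_k\to K$ locally in the Hausdorff distance, and that in each component of $\R^2\setminus K$ there are rigid motions $a_k$ with $u_k-a_k\to u$ in $L^2_{\rm loc}$.
\item[(ii)] {\rm(\cite[Proposition 1.1]{LLL})} If $(u,K)$ is a minimizer in $\Omega\supset B_\ell(y)$ and $y\notin K$, there is a $1$-Lipschitz curve $\gamma:[0,\ell]\to\Omega\setminus K$ with $\gamma(0)=y$ and $\dist(\gamma(t),K)\ge c_*t$.
\item[(iii)] {\rm(\cite[Sections 2.2 and 4]{FLS})} If $(u,K)$ is an absolute minimizer in $B_r(x)$, with $x\in K$ and $\eta+1/j\le\varepsilon_*$, then $K\cap B_{c_*r}(x)$ is a $C^{1,1/4}$ graph crossing the ball. The estimates in the proof are scale invariant and depend only on $\A$.
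\end{itemize}
\end{theorem}

\begin{lemma}\label{lem:abs}
Let $(u,K)$ be a minimizer in $\Omega\supset B_r$ with $\varepsilon:=\beta(0,r)<c_*/8$. Then it is an absolute minimizer in $B_{r/2}$.
\end{lemma}

\begin{proof}
Let $H$ realize $\beta(0,r)$. The set $O:=\{x\in B_r:\dist(x,H)>\varepsilon r\}$ is connected and misses $K$. By Theorem~\ref{thm:known}(ii) with $\ell=r/4$, each point of $B_{r/2}\setminus K$ is joined in $\Omega\setminus K$ to a point of $B_{3r/4}$ at distance more than $2\varepsilon r$ from $K$. Such a point lies in $O$. So $B_{r/2}\setminus K$ lies in one component of $\Omega\setminus K$.

Let $(v,L)$ be a competitor in a ball $B\Subset B_{r/2}$, and consider a path in $\Omega\setminus L$ with endpoints outside $B$. If it misses $B$, then it misses $K$. If it enters $B$, its initial and final parts join the endpoints to $\partial B\setminus K$ without meeting $K$. In both cases the endpoints are not separated by $K$. Hence every such competitor is topological.
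\end{proof}

\end{document}
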